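\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, fullpage, enumerate, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\sff}{{\rm II}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Tori with Normal Curvature at Most $\sqrt3$ Need Quadratic Codimension}
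\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using slicings by $\mu$-bubbles, we prove that an $n$-torus immersed in the unit ball of $\R^N$ with normal curvature at most $\sqrt3$ has $N\ge cn^2$, where $c>0$ is an absolute constant. This confirms a conjecture of Gromov, whose examples show that the order $n^2$ is optimal.

More generally, if a closed $n$-manifold with a map of non-zero degree to the torus is immersed in this ball with normal curvature at most $\sqrt{3+\varepsilon}$, then $N\ge c\min\{n,1/\varepsilon\}^2$.
\end{abstract}

\maketitle

\section{Introduction}

How much must a closed manifold bend to fit in the closed unit ball $\B^N\subset\R^N$? Gromov \cite{Gro22,Gro25} studied this question for the following measure of bending.

\begin{defn}
The \emph{normal curvature} of a smooth immersion $x:M^n\to\R^N$ with second fundamental form $A$ is the supremum of $|A(v,v)|$ over all unit tangent vectors $v$.
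\end{defn}

The Clifford torus in $\B^{2n}$ has normal curvature $\sqrt n$. Gromov found that in higher codimension the torus can be immersed with curvature bounded independently of $n$. Petrunin showed that his constant is the best possible.

\begin{thm}[{\cite[2.A]{Gro25}, \cite{Pet24}}]\label{thm: GP}
There is an absolute constant $C_0$ such that, for every $\eta>0$, the torus $\T^n$ immerses in some $\B^N$ with $N\le C_0n^2$ and normal curvature at most $\sqrt{3n/(n+2)}+\eta$. Every immersion $\T^n\to\B^N$ has normal curvature at least $\sqrt{3n/(n+2)}$.
\end{thm}

Petrunin's proof rests on the Geroch conjecture, a theorem of Schoen--Yau \cite{SY79,SY17} and Gromov--Lawson \cite{GL80}. The subject has since been developed by Chodosh and Li \cite{CL26} and Raffaelli \cite{Raf26}, among others. Yakovlev \cite{Yak26} showed that tori attaining Petrunin's bound are flat.

Theorem~\ref{thm: GP} leaves open how many dimensions are needed. In \cite[Section 2]{Gro25} Gromov proposed the following as conceivable, and remarked that no method was available to exclude even $N\le 3n$.

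\begin{conj}[Gromov]\label{conj}
The torus $\T^n$ has no immersion in $\B^N$ with normal curvature at most $\sqrt3$ when $N\ll n^2$.
\end{conj}

The bound $\sqrt3$ lies strictly above Petrunin's, so the induced metric need not be flat and no rigidity theorem applies. In this paper we prove the conjecture in a more general form. Following Gromov, call a closed connected oriented $n$-manifold \emph{overtoric} if it has a map of non-zero degree to $\T^n$.

\begin{thm}\label{thm: main}
There is an absolute constant $c>0$ with the following property. Let $\varepsilon>0$, and suppose that an overtoric $n$-manifold is immersed in $\B^N$ with normal curvature at most $\sqrt{3+\varepsilon}$. Then
\[
N\ge c\min\{n,1/\varepsilon\}^2 .
\]
\end{thm}

Taking $\varepsilon=1/n$ and using Theorem~\ref{thm: GP}, we obtain the sharp order.

\begin{cor}
The least $N$ for which $\T^n$ immerses in $\B^N$ with normal curvature at most $\sqrt3$ satisfies $cn^2\le N\le C_0n^2$.
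\end{cor}

We have not computed $c$, so the theorem does not decide particular small values of $n$. We also do not know whether $\varepsilon^{-2}$ is the right order when $\varepsilon\gg1/n$.

Here is the idea of the proof. The Gram tensor $\la A_{ij},A_{kl}\ra$ has rank at most $N$. It is determined by its symmetrization and by the Riemann tensor. Near Petrunin's bound the symmetrization is close to an isotropic tensor of rank about $n^2/2$. So if $N\ll n^2$, the Riemann tensor must be large, although the scalar curvature is almost non-negative in the spectral sense. To exclude this we slice the manifold down to a point. The normal of each slice is almost parallel, which controls one layer of the Riemann tensor after an integration by parts. Each such estimate is fed into the weight used for the next slice. In the end all of them hold at one point and can be added.

Weighted slicing is due to Schoen and Yau \cite{SY79,SY17}, and $\mu$-bubbles to Gromov \cite{Gro96}. We take $\mu$-bubbles in a covering space, as do Chodosh--Li \cite{CL24} and Chen \cite{Che22}, and keep the second fundamental forms of all slices, as do Brendle--Hirsch--Johne \cite{BHJ24} and Chen. Since $n$ is large, the slices can be singular. We treat them with the shielding principle of Lesourd--Unger--Yau \cite{LUY24} and with functions that blow up on the singular set, following Bi--Hao--He--Shi--Zhu \cite{BHHSZ26} and Brendle--Wang \cite{BW26}. Closely related descent schemes appear in \cite{BZ26,Bi26,Jia26}. We prove our version in full, because we need it to leave the metric unchanged and to retain the second fundamental form.

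Section 2 contains estimates for immersions of small normal curvature. In Section 3 we prove the descent result, Theorem~\ref{thm: descent}. In Section 4 we show that a small $N$ yields a tensor that pairs strongly with the curvature. Section 5 rules out such a tensor and completes the proof of Theorem~\ref{thm: main}.

\section{Extrinsic Preliminaries}

In Sections 2, 4 and 5, $x:M^n\to\B^N$ is an immersion of a closed connected manifold, with the induced metric, and
\begin{equation}\label{eq: standing}
\frac1n\le\varepsilon\le\frac1{16},\qquad \kappa=\sqrt{3+\varepsilon}\le\frac74,\qquad |A(v,v)|\le\kappa|v|^2,\qquad \sigma=\varepsilon n^2\ge n .
\end{equation}
The letter $C$ denotes absolute constants; in particular they do not depend on $n$ or $N$. Unless stated otherwise, tensors carry the Hilbert--Schmidt norm, summed over all indices. We have $A=\nabla^2x$ and $H=\tr A=\Delta x$, and the Gauss equation reads
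\[
\Rm_{ijkl}=\la A_{ik},A_{jl}\ra-\la A_{il},A_{jk}\ra .
\]

\begin{lem}\label{lem: bounds}
Let $u$ be a unit tangent vector.
\begin{enumerate}[(i)]
\item $|A(u,\cdot)|^2\le\kappa^2n$ and $|A|\le\kappa n$.
\item For any division of its four indices into two pairs, $\Rm$ is a bilinear form of operator norm at most $7n$ on $2$-tensors.
\item $|\Rm(u,\cdot,\cdot,\cdot)|\le7n$. The operator norms of $\Rm(\cdot,u,\cdot,u)$ and $\Ric$ are at most $7$ and $7n$.
\end{enumerate}
\end{lem}

\begin{proof}
Polarization gives $|A(u,v)|\le\kappa|u||v|$. This proves (i) and the last sentence of (iii). For $2$-tensors $Z,Z'$, the singular value decomposition gives $|\sum Z_{ij}A_{ij}|\le\kappa\sqrt n|Z|$. With (i), this bounds $|\Rm(u,\cdot,\cdot,\cdot)|$ by $2\kappa^2n\le 7n$. If $A^\alpha$ are the components of $A$, then $\sum_\alpha(A^\alpha)^2\le\kappa^2n$ by (i), so
\[
\Big|\sum\la A_{ij},A_{kl}\ra Z_{ik}Z'_{jl}\Big|=\Big|\sum_\alpha\la A^\alpha Z,Z'A^\alpha\ra\Big|\le\kappa^2n|Z||Z'| .
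\]
These two estimates cover all pairings in (ii).
\end{proof}

Let $\Sigma^\ell$ be a submanifold of $M$ or of a covering of $M$; it need not be closed or complete. Denote its second fundamental form in $M$ by $B$, and put $h=\tr B$. For a bundle-valued $1$-form $Z$ on $\Sigma$, put $(\curl Z)_{ij}=\nabla_iZ_j-\nabla_jZ_i$.

\begin{lem}\label{lem: div curl}
Let $Z$ be a compactly supported $1$-form on $\Sigma$ with values in $(T^*M)^{\otimes p}\otimes\R^q$, where $p\le2$. Put $\mathcal E=\int_\Sigma(n+|h|^2+|B|^2)|Z|^2$. Then
\[
\int_\Sigma|\dv Z|^2\le\int_\Sigma|\nabla Z|^2+C\mathcal E,\qquad
\int_\Sigma|\nabla Z|^2\le\int_\Sigma\big(|\curl Z|^2+|\dv Z|^2\big)+C\mathcal E .
\]
\end{lem}

\begin{proof}
Integrate by parts twice. The difference of $\int|\dv Z|^2$ and $\int\sum\la\nabla_iZ_j,\nabla_jZ_i\ra$ is the integral of $\Ric_\Sigma(Z,Z)$ and of $p$ pairings of $\Rm$ with $Z\otimes Z$. By Lemma~\ref{lem: bounds} and the Gauss equation for $\Sigma\subset M$, it is at most $C\mathcal E$ in absolute value. Finally, $\sum\la\nabla_iZ_j,\nabla_jZ_i\ra=|\nabla Z|^2-\frac12|\curl Z|^2$.
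\end{proof}

Let $A_\Sigma$ be the restriction of $A$ to $T\Sigma$, and define
\[
H_\Sigma=\tr A_\Sigma,\qquad D_\Sigma=\kappa^2\ell(\ell+2)-|H_\Sigma|^2-2|A_\Sigma|^2,\qquad W_\Sigma=|H_\Sigma+\ell x|^2+D_\Sigma .
\]
The number $D_\Sigma$ is the mean of $\kappa^2|v|^4-|A(v,v)|^2$ for a standard Gaussian vector $v\in T\Sigma$, so $D_\Sigma\ge0$. For $\Sigma=M$ we write $D$ and $W$. The next lemma extends the computation in \cite{Pet24} to submanifolds.

\begin{lem}\label{lem: Petrunin}
For all $\psi\in C_c^\infty(\Sigma)$,
\[
\int_\Sigma\big(3|\nabla\psi|^2+R_\Sigma\psi^2\big)\ge\int_\Sigma\Big(\frac12W_\Sigma+\frac14|h|^2-|B|^2-4\sigma\Big)\psi^2 .
\]
\end{lem}

\begin{proof}
Write $x=x^\top+x^\perp$ for the parts tangent and normal to $M$, and $x^\Sigma$ for the part tangent to $\Sigma$. Along a unit speed geodesic of $M$ we have $\la x,x'\ra'\ge1-\kappa\ge-\frac34$. Following the geodesic in the direction of $x^\top$ for time $\frac43|x^\top|$ therefore increases $|x|^2$ by at least $\frac43|x^\top|^2$. Hence $1-|x|^2\ge\frac43|x^\top|^2$, that is,
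\begin{equation}\label{eq: tangential}
1-|x^\perp|^2\ge\tfrac73|x^\top|^2 .
\end{equation}
The Gauss equation gives
\[
R_\Sigma=\tfrac32|H_\Sigma|^2-\tfrac12\kappa^2\ell(\ell+2)+\tfrac12D_\Sigma+|h|^2-|B|^2,
\]
and $\frac12\kappa^2\ell(\ell+2)\le\frac32\ell^2+4\sigma$. Since $\dv_\Sigma x^\Sigma=\ell+\la H_\Sigma+h,x\ra$, we obtain
\begin{align*}
R_\Sigma\ge{}&\tfrac32|H_\Sigma+\ell x^\perp|^2+\tfrac12D_\Sigma+\tfrac32\ell^2(1-|x^\perp|^2)\\
&-3\ell\dv_\Sigma x^\Sigma+3\ell\la h,x\ra+|h|^2-|B|^2-4\sigma .
\end{align*}
Multiply by $\psi^2$, integrate the divergence by parts, and use
\[
6\ell\psi\la\nabla\psi,x^\Sigma\ra\ge-3|\nabla\psi|^2-3\ell^2|x^\Sigma|^2\psi^2,\qquad
3\ell\la h,x\ra\ge-\tfrac34|h|^2-3\ell^2|x^\top-x^\Sigma|^2 .
\]
By \eqref{eq: tangential}, a term $\frac12\ell^2|x^\top|^2$ remains. The lemma follows from
$|H_\Sigma+\ell x|^2=|H_\Sigma+\ell x^\perp|^2+\ell^2|x^\top|^2$.
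\end{proof}

\section{$\mu$-bubbles}

This section is intrinsic, and its constants $C'$ may depend on all the data. Let $Y^d$ be an oriented Riemannian manifold without boundary, possibly incomplete or disconnected. For a smooth map $m:Y\to\R^d$ put
\[
\cL(m)=\tfrac34|m|^2-2\|dm\|_1,
\]
where $\|\cdot\|_1$ is the sum of the singular values.

\begin{defn}
Let $d\ge1$. A \emph{confining field} on $Y$ is a map $m=F/\delta$, where $F:Y\to\R^d$ and $\delta:Y\to(0,\infty)$ are smooth and satisfy the following conditions.
\begin{itemize}
\item The set $\{\delta\ge t\}$ is compact for every $t>0$.
\item Outside a compact set,
\begin{equation}\label{eq: collar}
|\nabla\delta|<\tfrac1{20}|F|,\qquad \delta\|dF\|_1<\tfrac1{20}|F|^2 .
\end{equation}
\item The degree of $F$ at $0$ is non-zero. (The zero set of $F$ is compact by \eqref{eq: collar}.)
\end{itemize}
For $d=0$ we require $Y$ to be finite and non-empty, and set $m=0$.

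Let $a\in[\frac34,1]$ and let $V$ be a continuous function. The pair $(Y,V)$ is \emph{$a$-admissible} if there is a confining field $m$ such that
\[
\int_Y\Big(4|\nabla\psi|^2+\big(R_Y+a\cL(m)\big)\psi^2\Big)\ge\int_YV\psi^2\qquad\text{for all }\psi\in C_c^\infty(Y).
\]
In dimension zero this says that $V\le0$ on a finite non-empty set.
\end{defn}

\begin{thm}\label{thm: descent}
Let $(Y^d,V)$ be $a$-admissible with $d\ge1$, and let $\eta>0$. Then there is a smooth oriented hypersurface $\Sigma\subset Y$, with second fundamental form $\sff$, such that $(\Sigma,V+|\sff|^2-\eta)$ is $a$-admissible for the induced metric.
\end{thm}

We will rescale $m$ by functions $q\ge1$. The triangle inequality gives
\begin{equation}\label{eq: rescale}
\cL(qm)-\cL(m)\ge\tfrac34(q^2-1)|m|^2-2(q-1)\|dm\|_1-2|m||\nabla q| .
\end{equation}

\begin{lem}\label{lem: truncation}
Suppose that \eqref{eq: collar} holds at a point where $\delta>t>0$. Then at this point $\|dm\|_1\le\frac1{10}|m|^2$, the pair $(F,\delta-t)$ satisfies \eqref{eq: collar}, and $\cL(F/(\delta-t))\ge\cL(F/\delta)$.
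\end{lem}

\begin{proof}
The first two claims are immediate. For $q=\delta/(\delta-t)$ we have $|\nabla q|=q(q-1)|\nabla\delta|/\delta\le\frac1{20}q(q-1)|m|$. Hence the right side of \eqref{eq: rescale} is non-negative.
\end{proof}

On a compact set where $\delta$ is positive, replacing $\delta$ by $\delta-t$ changes $\cL(m)$ by $o(1)$ as $t\to0$.

\begin{proof}[Proof of Theorem~\ref{thm: descent}]
It suffices to prove the theorem with $5\eta$ in place of $\eta$.

\smallskip
\textbf{Step 1: a compact domain and a weight.}
Take a small regular value $t_1$ of $\delta$, let $X=\{\delta\ge t_1\}$, and rename $\delta-t_1$ as $\delta$. Then \eqref{eq: collar} holds on $\partial X$. By Lemma~\ref{lem: truncation}, $\cL(m)$ has decreased by at most $\eta$ in the interior of $X$.

Choose a smooth function $U$ that lies below the original $V-a\cL(m)$ by at most $\eta$. On each component of a larger compact smooth domain, let $e^{w/2}$ be a first Dirichlet eigenfunction of $-4\Delta+R_Y-U$. The eigenvalue is non-negative. So $w$ is smooth near $X$, and
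\begin{equation}\label{eq: weight}
S:=R_Y-2\Delta w-|\nabla w|^2\ge V-a\cL(m)-2\eta\qquad\text{in }\operatorname{int}X .
\end{equation}

\smallskip
\textbf{Step 2: the $\mu$-bubble.}
Write $F=(F_1,\hat F)$ and $m=(m_1,\hat m)$. Let $\Xi$ be the compact subset of $\partial X$ on which $|\nabla\delta|\ge\frac1{20}|\hat F|$. By \eqref{eq: collar}, $F_1\ne0$ on $\Xi$. Fix a regular value $b$ of $F_1$ with $|b|<|F_1|$ on $\Xi$.

For $t>0$, let $\delta_t$ be a smooth positive function on $X$ that equals $\delta$ on $\{\delta\ge t\}$ and is at most $t$ elsewhere. Put $\varphi_t=aF_1/\delta_t$. Let $E$ minimize
\[
\int_{\partial^*E\cap X}e^w+\int_{E\cap X}\varphi_te^w
\]
among sets of locally finite perimeter that agree with $\{F_1<b\}$ outside $X$. The first integral includes any perimeter on $\partial X$.

We claim that $\Xi$ has an open neighborhood $\cN$, independent of small $t$, on which $F_1\neq0$ and $E=\{F_1<0\}$. Let $p\in\Xi$ with $F_1(p)>0$. Take a small closed geodesic ball that meets $X$ only at $p$, and let $\mathcal B$ be the concentric open ball whose radius is larger by $s$. Then $E\cap\mathcal B\subset X$. The outward normal of $\mathcal B$ extends to a radial field of length at most $1$ whose weighted divergence is bounded independently of $s$. By the divergence theorem, removing $\mathcal B$ from $E$ increases the weighted perimeter by at most $C'\int_{E\cap\mathcal B}e^w$. But $\varphi_t>C'$ on $\mathcal B\cap X$ when $s$ and $t$ are small. So $E\cap\mathcal B$ is null. If $F_1(p)<0$, argue with the complement of $E$. Compactness of $\Xi$ proves the claim.

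By the definition of $\Xi$, there is $t_0>0$ such that $(\hat F,\delta)$ satisfies \eqref{eq: collar} on the compact set $X_0=\{0\le\delta\le t_0\}\setminus\cN$. Fix $t<t_0$ so small that the claim holds and that replacing $\delta$ by $\delta-t$ changes $|\hat m|^2$ and $d\hat m$ on $\{\delta\ge t_0\}$ by so little that $\cL(\hat m)$, on any hypersurface, changes there by at most $\eta$. Put $\Gamma=\partial E\cap\operatorname{int}X$. Then $\Gamma\cap\{\delta\le t_0\}\subset X_0$.

The $\mu$-bubble $\Gamma$ is smooth outside a relatively closed singular set. This set is empty if $d\le7$, and its compact subsets have upper Minkowski dimension at most $d-8$ otherwise; see \cite{CN13} and \cite[Theorem 3.34]{BW26}. Let $\cS$ be the singular set of $\Gamma$ in $\{\delta\ge t\}$, and let $\Sigma$ be the regular part of $\Gamma$ in $\{\delta>t\}$.

Let $\nu$ be the outward normal of $E$. The first variation says that the mean curvature of $\Sigma$ equals $-\partial_\nu w-am_1$. The second variation says that, for $\phi\in C_c^\infty(\Sigma)$,
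\[
\int_\Sigma|\nabla\phi|^2e^w\ge\int_\Sigma\Big(|\sff|^2+\Ric_Y(\nu,\nu)-\nabla^2w(\nu,\nu)-a\partial_\nu m_1\Big)\phi^2e^w .
\]
Put $S_\Sigma=R_\Sigma-2\Delta_\Sigma w-|\nabla_\Sigma w|^2$. By the Gauss equation, twice the bracket equals
\[
S-S_\Sigma+|\sff|^2+a^2m_1^2-2a\partial_\nu m_1 .
\]
For $\psi=\phi e^{w/2}$ we have $\int(4|\nabla\psi|^2+R_\Sigma\psi^2)=\int(4|\nabla\phi|^2+S_\Sigma\phi^2)e^w$. Moreover $a^2\ge\frac34a$, and $\|dm\|_1\ge|\partial_\nu m_1|+\|d(\hat m|_\Sigma)\|_1$ because passing to the diagonal blocks of a matrix does not increase $\|\cdot\|_1$. With \eqref{eq: weight}, these facts give
\begin{equation}\label{eq: stability}
\int_\Sigma\Big(4|\nabla\psi|^2+\big(R_\Sigma+a\cL(\hat m)\big)\psi^2\Big)\ge\int_\Sigma(V+|\sff|^2-2\eta)\psi^2+2\int_\Sigma|\nabla\phi|^2e^w .
\end{equation}
Here and below, $\cL(\hat m)$ is computed on $\Sigma$.

If $d=1$, then $\Xi=\partial X$ and $\Sigma=\Gamma$ is finite. It is non-empty, since $F_1$ has opposite signs at the ends of some component of $X$. This finishes that case, so assume $d\ge2$.

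\smallskip
\textbf{Step 3: the degree.}
Choose a small $z\in\R^{d-1}$ that is a regular value of $\hat F$ on $X$, on $\partial X$ and on the regular part of $\Gamma$, and is not a value of $\hat F$ on the singular set. Then $\hat F^{-1}(z)\subset X$ is a compact oriented $1$-manifold with endpoints in $\cN$. The signed number of its endpoints with $F_1<0$ is $\pm\deg F$. These are exactly the endpoints in $E$. So the $1$-manifold has non-zero intersection number with $\Gamma$. All intersection points lie in $\{\delta>t_0\}$, so $\hat F-z$ has non-zero degree on $\Sigma$.

Replace $\hat F$ by $\hat F-z$, and then $\delta$ by $\delta-t$. If $z$ is small enough, Lemma~\ref{lem: truncation} shows that \eqref{eq: stability} still holds with $4\eta$ in place of $2\eta$. Now $\hat F\ne0$ on $\cS$, the pair $(\hat F,\delta)$ satisfies \eqref{eq: collar} on and near $\Gamma\cap\{\delta=0\}$, and
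\begin{equation}\label{eq: dm}
\|d\hat m\|_1\le\tfrac1{10}|\hat m|^2+C'\qquad\text{on }\Sigma .
\end{equation}
If $\cS$ is empty, then $\hat m$ is a confining field and we are done.

\smallskip
\textbf{Step 4: the singular set.}
Let $\ell=d-1\ge7$. Embed $X$ isometrically in a Euclidean space, in which $\Sigma$ then has bounded mean curvature. Let $r$ be the Euclidean distance to $\cS$. For $j\ge0$ choose a $2^{-j}$-dense set $\cS_j\subset\cS$ with at most $C'2^{j(\ell-6)}$ points, and define on $\Sigma$
\[
G(y)=\sum_{j\ge0}2^{-j(\ell-11/2)}\sum_{p\in\cS_j}|y-p|^{-\beta},\qquad\beta=\ell-\tfrac52 .
\]
The coefficients have finite sum. Also $G\ge r^{-3}/C'$ and $|\nabla G|\le C'G/r$. For $\Delta_w=\Delta_\Sigma+\la\nabla w,\nabla\,\cdot\,\ra$ we have
\[
\Delta_w|y-p|^{-\beta}\le-\tfrac\beta2|y-p|^{-\beta-2}+C'|y-p|^{-\beta-1},
\]
since $\ell-\beta-2=\frac12$. So for each $\Lambda>0$ there is $C_\Lambda>0$ with $-\Delta_wG\ge\Lambda G-C_\Lambda$.

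For small $\lambda>0$, put $v=\sqrt{1+\lambda G}$ and $q=1+\lambda v$. The inequality $\int|\nabla\phi|^2e^w\ge-\int v^{-1}(\Delta_wv)\phi^2e^w$ gives
\begin{equation}\label{eq: Hardy}
2\int_\Sigma|\nabla\phi|^2e^w\ge\int_\Sigma\Big(2|\nabla\log v|^2+\Lambda(1-v^{-2})-\lambda C_\Lambda\Big)\psi^2 .
\end{equation}
From \eqref{eq: rescale}, \eqref{eq: dm} and $|\nabla q|=(q-1)|\nabla\log v|$ we get
\[
\cL(q\hat m)-\cL(\hat m)+2|\nabla\log v|^2\ge\tfrac14(q-1)^2|\hat m|^2-2C'(q-1),
\]
with $C'$ as in \eqref{eq: dm}. Where $v\le2$, the right side is at least $-4C'\lambda$. For small $\lambda$, the set $\{v\ge2\}$ lies in a fixed neighborhood of $\cS$ on which $|\hat m|\ge c_1>0$. There the right side is at least $-4(C'/c_1)^2$. Choose first $\Lambda$ with $\frac34\Lambda\ge4(C'/c_1)^2$, and then $\lambda$ small. Since $a\le1$, \eqref{eq: stability} and \eqref{eq: Hardy} give
\[
\int_\Sigma\Big(4|\nabla\psi|^2+\big(R_\Sigma+a\cL(q\hat m)\big)\psi^2\Big)\ge\int_\Sigma(V+|\sff|^2-5\eta)\psi^2 .
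\]

It remains to check that $q\hat m=\hat F/(\delta/q)$ is confining. A divergent sequence in $\Sigma$ has a subsequence converging to a point of $\cS$ or of $\Gamma\cap\{\delta=0\}$. In both cases $\delta/q\to0$ and $\hat F$ has a non-zero limit. With $\lambda$ fixed, we have
\[
|\nabla(\delta/q)|\le|\nabla\delta|/q+C'\delta r^{1/2}.
\]
In the first case this tends to zero. In the second case its upper limit is at most the limit of $|\nabla\delta|$, which is strictly less than that of $\frac1{20}|\hat F|$. So \eqref{eq: collar} holds outside a compact subset of $\Sigma$.
\end{proof}

\section{Test Tensors}

We return to the setting of \eqref{eq: standing}. No topological hypothesis is used in this section.

\begin{defn}
A \emph{$\tau$-test tensor} is a smooth $4$-tensor $P$ on $M$ such that $P_{ijkl}=-P_{jikl}=P_{klij}$ and $|P(\cdot,\cdot,\cdot,u)|^2\le\tau/n$ for every unit vector $u$.
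\end{defn}

For $K\ge1$, a test tensor $P$ and a smooth function $w$, put
\[
\Phi_K(P,w)=R-2\Delta w-|\nabla w|^2+\la\Rm,P\ra-K|\nabla P|^2 .
\]

\begin{prop}\label{prop: existence}
For all $K\ge1$ and $\tau>0$ there is $\theta=\theta(K,\tau)>0$ with the following property. If $\varepsilon^2N\le\theta$, then there are a $\tau$-test tensor $P$ and a smooth function $w$ with $\Phi_K(P,w)>K\sigma$ on $M$.
\end{prop}

We first obtain the inequality on average, with respect to any given density. In the next two lemmas $\psi$ is a positive smooth function with $\int_M\psi^2=1$, and $I=\int_M|\nabla\psi|^2$. Since we have no bound on $\nabla A$, we begin by regularizing $A$.

\begin{lem}\label{lem: regularize}
There is a smooth $\R^N$-valued symmetric $2$-tensor $\tilde A$ with $|\tilde A(v,v)|\le\kappa|v|^2$ such that
\[
\int_M|A-\tilde A|^2\psi^2\le C\int_MW\psi^2,\qquad\int_M|\nabla\tilde A|^2\psi^2\le Cn^2(n+I).
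\]
\end{lem}

\begin{proof}
Let $\|\cdot\|$ denote the $L^2$ norm and put $f=\psi(H+nx)$. Then $\|f\|^2\le\int W\psi^2$ and $\|f\|\le3n$. Solve $\Delta\phi-n\phi=f$ for $\phi:M\to\R^N$. The spectral theorem gives $\|\Delta\phi\|\le\|f\|$ and $4n\|\nabla\phi\|^2\le\|f\|^2$. By Bochner's formula and Lemma~\ref{lem: bounds}, $\|\nabla^2\phi\|^2\le3\|f\|^2$.

Put $U=\psi A-\nabla^2\phi$. For any map $y:M\to\R^N$ we have
\[
|\curl\nabla^2y|\le7n|\nabla y|,\qquad\dv\nabla^2y=\nabla\Delta y+\Ric(\nabla y).
\]
Apply this to $x$ and $\phi$, and note that $|\nabla x|^2=n$. In $\dv U$ the derivatives of $H$ cancel, because $\psi\nabla H-\nabla f=-n\psi\nabla x-(H+nx)\nabla\psi$. Hence
\[
|\curl U|+|\dv U|\le C\big(n^{3/2}\psi+n|\nabla\psi|+n|\nabla\phi|\big).
\]
Since $\|U\|\le Cn$ and $\|\nabla\phi\|^2\le Cn$, Lemma~\ref{lem: div curl} gives $\|\nabla U\|^2\le Cn^2(n+I)$.

In each fiber let $\pr$ be the nearest point projection onto the convex set of tensors $A'$ with $|A'(v,v)|\le\kappa|v|^2$. These sets are invariant under parallel transport and contain $A$. Put $\tilde A=\pr(U/\psi)$. Then $\psi|A-\tilde A|\le|\nabla^2\phi|$, which is the first estimate.

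The map $\pr$ is $1$-Lipschitz and is constant on the ray from $\pr(y)$ through $y$. Therefore
\[
|\pr(ty)-\pr(y)|\le|t-1|\,|\pr(y)|\le|t-1|\kappa n\qquad(t>0).
\]
It follows that $\psi|\nabla\tilde A|\le|\nabla U|+\kappa n|\nabla\psi|$ almost everywhere, which gives the second estimate.

If $W\equiv0$, then $\tilde A=A$ is smooth. Otherwise we mollify the Lipschitz tensor $\tilde A$ in local orthonormal frames and patch with a partition of unity. This preserves the convex constraint and, after enlarging $C$, both estimates.
\end{proof}

\begin{lem}\label{lem: average}
If $\varepsilon^2N\le\theta(K,\tau)$, then there is a $\tau$-test tensor $P$, depending on $\psi$, with
\[
\frac72I+\int_M\big(R+\la\Rm,P\ra-2K|\nabla P|^2\big)\psi^2\ge(K+1)\sigma .
\]
\end{lem}

\begin{proof}
Regard $A$ and $\tilde A$ as linear maps $TM\otimes TM\to\R^N$. Put $s=n^2/(16N)$, and define
\[
\Pi=\tilde A^*\tilde A\,(s+\tilde A^*\tilde A)^{-1}.
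\]
This operator vanishes on skew tensors, satisfies $0\le\Pi\le1$, and has rank at most $N$. With $L=8(K+6)$ and $\beta=L\varepsilon$, set
\[
P_{ijkl}=\tfrac\beta2\big(\Pi_{ik,jl}-\Pi_{il,jk}\big).
\]
This tensor has the required symmetries. Since $\Pi^2\le\tilde A^*\tilde A/s$, for a unit vector $u$ we have
\[
|P(\cdot,\cdot,\cdot,u)|^2\le\beta^2|\tilde A(u,\cdot)|^2/s\le CL^2\theta/n .
\]
So $P$ is a $\tau$-test tensor when $\theta$ is small.

Write $T=\tilde A/\sqrt s$ and $J=(1+T^*T)^{-1}$. Then $\nabla\Pi=J\big((\nabla T)^*T+T^*\nabla T\big)J$, and $TJ$ has operator norm at most $\frac12$. Hence $|\nabla\Pi|\le|\nabla\tilde A|/\sqrt s$, and Lemma~\ref{lem: regularize} gives
\begin{equation}\label{eq: grad P}
\int_M|\nabla P|^2\psi^2\le CL^2\theta(n+I).
\end{equation}

Next we estimate the pairing with $\Rm$. Let
\[
Q_{ijkl}=\la A_{ij},A_{kl}\ra+\la A_{ik},A_{jl}\ra+\la A_{il},A_{jk}\ra .
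\]
This tensor is totally symmetric, and the Gauss equation gives
\begin{equation}\label{eq: pairing}
\beta^{-1}\la\Rm,P\ra=\tfrac32|A\Pi^{1/2}|^2-\tfrac12\la Q,\Pi\ra .
\end{equation}
We have $|\tilde A|^2-|\tilde A\Pi^{1/2}|^2=s\tr\Pi\le n^2/16$. So $|A|\le|A\Pi^{1/2}|+\frac n4+2|A-\tilde A|$. The definition of $D$ and the bound $|H|^2\le2n^2+2|H+nx|^2$ give $|A|^2\ge\frac12n^2-W$. Together,
\begin{equation}\label{eq: first term}
\tfrac32|A\Pi^{1/2}|^2\ge\tfrac5{32}n^2-\tfrac12W-6|A-\tilde A|^2 .
\end{equation}

Write $Q=\kappa^2Q^0-Q^1$, where $Q^0_{ijkl}=\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}$. The quartic
\[
p(v)=Q^1(v,v,v,v)=3\big(\kappa^2|v|^4-|A(v,v)|^2\big)
\]
is non-negative and has Gaussian mean $3D$. For polynomials of degree at most $4$, Gaussian hypercontractivity gives $\|p\|_4\le9\|p\|_2$ in every dimension \cite[Theorem 5.10]{Jan97}. By H\"older's inequality, $\|p\|_2\le81\|p\|_1$. The component of $p$ of Hermite degree $4$ has norm $\sqrt{24}\,|Q^1|$. So $|Q^1|\le50D$. Also $|\Pi|\le\sqrt N$ and $\la Q^0,\Pi\ra\le n+2N\le3N$. Therefore
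\[
\tfrac12\la Q,\Pi\ra\le5N+25\sqrt N\,W .
\]
Since $\varepsilon\ge1/n$, we have $N\le\theta n^2$, and $5N\le n^2/32$ for small $\theta$. Now \eqref{eq: pairing}, \eqref{eq: first term} and Lemma~\ref{lem: regularize} give
\[
\int_M\la\Rm,P\ra\psi^2\ge\frac L8\sigma-CL\sqrt\theta\int_MW\psi^2 .
\]
Combine this with \eqref{eq: grad P} and Lemma~\ref{lem: Petrunin} for $\Sigma=M$. The left side of the desired inequality is at least
\[
(K+2)\sigma+\frac12I-CKL^2\theta(n+I)+\Big(\frac12-CL\sqrt\theta\Big)\int_MW\psi^2 .
\]
For small $\theta$ this is at least $(K+1)\sigma$, because $n\le\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: existence}]
The $\tau$-test tensors form a convex set, and $\Phi_K$ is concave in $(P,w)$. So the continuous functions that lie below some $\Phi_K(P,w)-K\sigma$ form a convex subset of $C^0(M)$. Suppose that it contains no positive function. By the Hahn--Banach theorem there is a probability measure $\mu$ with
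\begin{equation}\label{eq: separation}
\int_M\Phi_K(P,w)\,d\mu\le K\sigma\qquad\text{for all }P,w .
\end{equation}

Fix a small $t>0$ and let $\psi^2=e^{t\Delta}\mu$. Take $P_0$ from Lemma~\ref{lem: average} and put $w_0=\log\psi^2$. Let $P_s$ and $w_s$ evolve by the heat equation $\partial_s=\Delta$, using the connection Laplacian for $P_s$. By the maximum principle for convex sets invariant under parallel transport, $P_s$ remains a $\tau$-test tensor. In particular it is uniformly bounded. The Bochner formulas give a constant $c_M$, independent of $t$ and $\psi$, such that
\begin{gather*}
(\partial_s-\Delta)|\nabla w_s|^2\le c_M|\nabla w_s|^2,\qquad
(\partial_s-\Delta)|\nabla P_s|^2\le c_M(|\nabla P_s|^2+1),\\
|(\partial_s-\Delta)\la\Rm,P_s\ra|\le c_M(|\nabla P_s|+1).
\end{gather*}
Hence the function
\[
\Psi_s=R-2\Delta w_s+\la\Rm,P_s\ra-e^{-(c_M+1)s}\Big(\frac98|\nabla w_s|^2+2K|\nabla P_s|^2\Big)
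\]
satisfies $(\partial_s-\Delta)\Psi_s\ge-c_M'$ for $s\le1$, with $c_M'$ also independent of $t$ and $\psi$. After an integration by parts, $\int\Psi_0\psi^2$ is the left side in Lemma~\ref{lem: average}. For small $t$ we have $\Phi_K(P_t,w_t)\ge\Psi_t$, and so
\[
\int_M\Phi_K(P_t,w_t)\,d\mu\ge\int_M\Psi_0\psi^2-c_M't\ge(K+1)\sigma-c_M't .
\]
This contradicts \eqref{eq: separation} when $t$ is small.
\end{proof}

\section{Proof of Theorem~\ref{thm: main}}

\subsection{The curvature seen by one slice}
Let $\Sigma$ be a submanifold of a covering of $M$, and let $\nu$ be a unit section of $TM|_\Sigma$. We write $\nabla\nu$ for its covariant derivative along $\Sigma$, taken in $TM$. For a test tensor $P$ and an orthonormal basis $\{e_i\}$ of $T\Sigma$, put
\[
\rho(\Sigma,\nu)=\sum_{i,j,l}\Rm(e_i,e_j,e_l,\nu)\,P(e_i,e_j,e_l,\nu).
\]
Let $(\nabla P)_\nu$ be the full covariant derivative of $P$ on $M$, with $\nu$ inserted in the last slot of $P$. Set $\alpha=1/(16n)$.

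\begin{lem}\label{lem: one slice}
There are absolute constants $\tau_0\in(0,28^{-2}]$ and $C_1>0$ such that, for every $\tau_0$-test tensor $P$, every $a\in[0,1]$ and every $\psi\in C_c^\infty(\Sigma)$,
\[
\alpha\int_\Sigma\big(4|\nabla\psi|^2+R_\Sigma\psi^2\big)\ge\int_\Sigma\Big(4a\rho(\Sigma,\nu)-\frac14|\nabla\nu|^2-C_1|(\nabla P)_\nu|^2-2\alpha|B|^2-5\alpha\sigma\Big)\psi^2 .
\]
\end{lem}

\begin{proof}
Let $\pi$ be the projection onto $T\Sigma$. Regard $Z=P(\pi\cdot,\pi\cdot,\pi\cdot,\nu)$ as a $1$-form on $\Sigma$ with values in $T^*M\otimes T^*M$. The derivative of $\pi$ in the direction $e_i$ has operator norm at most $|B(e_i,\cdot)|$. So
\[
|Z|^2\le\frac{\tau_0}n,\qquad|\nabla Z|\le|(\nabla P)_\nu|+\sqrt{\frac{\tau_0}n}\,\big(|\nabla\nu|+3|B|\big).
\]
Since $Z$ is skew in its first two slots, the Ricci identity gives
\[
\rho(\Sigma,\nu)=\pm2\sum_{i,j}Z(e_i,e_j,\nabla^2_{ij}\nu),
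\]
with a fixed sign. Integrating by parts once,
\begin{align*}
4\Big|\int_\Sigma\rho(\Sigma,\nu)\psi^2\Big|&\le8\int_\Sigma|\psi||\nabla\nu|\big(|\dv(\psi Z)|+|Z||\nabla\psi|\big)\\
&\le\frac18\int_\Sigma|\nabla\nu|^2\psi^2+C\int_\Sigma\big(|\dv(\psi Z)|^2+|Z|^2|\nabla\psi|^2\big).
\end{align*}
By Lemma~\ref{lem: div curl}, the last expression is at most
\[
\int_\Sigma\Big(\big(\tfrac18+C\tau_0\big)|\nabla\nu|^2+C|(\nabla P)_\nu|^2\Big)\psi^2+\frac{C\tau_0}n\int_\Sigma\Big(|\nabla\psi|^2+\big(n+|h|^2+|B|^2\big)\psi^2\Big).
\]
Choose $\tau_0$ with $C\tau_0\le1/64$, so that $C\tau_0/n\le\alpha/4$. Lemma~\ref{lem: Petrunin} gives
\[
\int_\Sigma\big(4|\nabla\psi|^2+R_\Sigma\psi^2\big)\ge\int_\Sigma\Big(|\nabla\psi|^2+\big(\tfrac14|h|^2-|B|^2-4\sigma\big)\psi^2\Big).
\]
Multiply this by $\alpha$ and combine it with the previous bound, using $n\le\sigma$.
\end{proof}

\subsection{Slicing down to a point}

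\begin{prop}\label{prop: obstruction}
Let $K=2C_1+4$, and suppose that $M$ is overtoric. Then no $\tau_0$-test tensor $P$ and smooth function $w$ satisfy $\Phi_K(P,w)>K\sigma$ on $M$.
\end{prop}

\begin{proof}
Suppose that such a pair exists. Pull back the covering $\R^n\to\T^n$ by a smooth map $M\to\T^n$ of non-zero degree. We obtain a covering $\Sigma_0$ of $M$ and a proper Lipschitz map $\Theta:\Sigma_0\to\R^n$ of non-zero degree. For $\lambda>0$ the map $m=\lambda\Theta$ is a confining field, with $\delta=(1+|\Theta|^2)^{-1/2}$ and $F=\lambda\delta\Theta$. For small $\lambda$ we have $\cL(m)\ge-1$. Also $\int4|\nabla\psi|^2\ge\int(-2\Delta w-|\nabla w|^2)\psi^2$ for compactly supported $\psi$. Hence $(\Sigma_0,V_0)$ is $1$-admissible, where
\[
V_0=K\sigma-1-\la\Rm,P\ra+K|\nabla P|^2 .
\]

For $0\le k\le n$ put
\[
a_k=(1-\alpha)^k\in[\tfrac{15}{16},1],\qquad b_k=\tfrac12-4\alpha k\in[\tfrac14,\tfrac12].
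\]
We construct successive oriented hypersurfaces $\Sigma_k\subset\Sigma_{k-1}$ with unit normals $\nu_k$. Let $B_k$ be the second fundamental form of $\Sigma_k$ in $\Sigma_0$, and let $\rho_k=\rho(\Sigma_k,\nu_k)$. The inductive claim is that $(\Sigma_k,a_kV_k)$ is $a_k$-admissible, where
\[
V_k=V_0+\sum_{i=1}^k\Big(4\rho_i-2C_1|(\nabla P)_{\nu_i}|^2\Big)+b_k|B_k|^2-\frac kn\sigma .
\]

Assume this for $k-1$. Theorem~\ref{thm: descent} gives $\Sigma_k\subset\Sigma_{k-1}$, with second fundamental form $\sff_k$, such that
\[
\big(\Sigma_k,\ a_{k-1}(V_{k-1}+|\sff_k|^2-\alpha\sigma)\big)
\]
is $a_{k-1}$-admissible. Multiply the defining inequality by $1-\alpha$, and add Lemma~\ref{lem: one slice} with $a=a_k$. Since $a_k\ge\frac12$, the pair $(\Sigma_k,a_kV')$ is $a_k$-admissible with the same confining field, where
\[
V'=V_{k-1}+|\sff_k|^2+4\rho_k-\tfrac12|\nabla\nu_k|^2-2C_1|(\nabla P)_{\nu_k}|^2-4\alpha|B_k|^2-11\alpha\sigma .
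\]
Let $B'$ and $B''$ be the restrictions of $B_{k-1}(\cdot,\cdot)$ and $B_{k-1}(\nu_k,\cdot)$ to $T\Sigma_k$. Then
\[
|B_k|^2=|B'|^2+|\sff_k|^2,\qquad|\nabla\nu_k|^2=|B''|^2+|\sff_k|^2,\qquad|B_{k-1}|^2\ge|B'|^2+2|B''|^2 .
\]
As $\frac14\le b_{k-1}\le\frac12$, it follows that
\[
b_{k-1}|B_{k-1}|^2+|\sff_k|^2\ge b_{k-1}|B_k|^2+\tfrac12|\nabla\nu_k|^2 .
\]
Since $11\alpha\le1/n$, we get $V'\ge V_k$. This completes the induction.

The last slice $\Sigma_n$ is a finite non-empty set on which $V_n\le0$. At one of its points, $\nu_1,\dots,\nu_n$ is an orthonormal basis of the tangent space of $M$, and $T\Sigma_k$ is spanned by the $\nu_i$ with $i>k$. In particular, $\sum_k|(\nabla P)_{\nu_k}|^2=|\nabla P|^2$.

Expand $\la\Rm,P\ra$ in this basis and group the terms by their least index $k$. By the symmetries of $\Rm$ and $P$, the terms in which $k$ occurs once add up to $4\rho_k$. In every other non-zero term, $k$ occurs once in each pair of slots. These terms add up to $4\sum_{i,j>k}\Rm_{ikjk}P_{ikjk}$. By Lemma~\ref{lem: bounds}, this has absolute value at most $4\cdot7\sqrt n\cdot\sqrt{\tau_0/n}\le1$. Therefore
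\[
\Big|\la\Rm,P\ra-4\sum_{k=1}^n\rho_k\Big|\le n ,
\]
and
\[
0\ge V_n\ge K\sigma-1-n-\sigma+(K-2C_1)|\nabla P|^2\ge(K-3)\sigma>0 .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Replacing $\varepsilon$ by $\max\{\varepsilon,1/n\}$ preserves the hypothesis and does not change the conclusion. So we may assume $\varepsilon\ge1/n$, and we must prove $\varepsilon^2N\ge c$. If $\varepsilon>1/16$, this holds for any $c\le1/256$. Otherwise \eqref{eq: standing} holds, and Propositions~\ref{prop: existence} and~\ref{prop: obstruction} show that $\varepsilon^2N>\theta(2C_1+4,\tau_0)$. The right side is an absolute constant.
\end{proof}

\begin{thebibliography}{BHHSZ26}

\bibitem[BHHSZ26]{BHHSZ26}
Y. Bi, T. Hao, S. He, Y. Shi, and J. Zhu.
A proof for the Riemannian positive mass theorem up to dimension 19.
arXiv:2603.02769, 2026.

\bibitem[BHJ24]{BHJ24}
S. Brendle, S. Hirsch, and F. Johne.
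A generalization of Geroch's conjecture.
\emph{Comm. Pure Appl. Math.} 77, 2024.

\bibitem[Bi26]{Bi26}
Y. Bi.
A note on the cube inequality.
arXiv:2610.28390, 2026.

\bibitem[BW26]{BW26}
S. Brendle and Y. Wang.
A dimension descent scheme for the positive mass theorem in arbitrary dimension.
arXiv:2604.08473, 2026.

\bibitem[BZ26]{BZ26}
Y. Bi and J. Zhu.
Positive scalar curvature obstructions via singular dimension descent.
arXiv:2606.20528, 2026.

\bibitem[Che22]{Che22}
S. Chen.
A generalization of the Geroch conjecture with arbitrary ends.
arXiv:2212.10014, 2022.

\bibitem[CL24]{CL24}
O. Chodosh and C. Li.
Generalized soap bubbles and the topology of manifolds with positive scalar curvature.
\emph{Ann. of Math.} 199, 2024.

\bibitem[CL26]{CL26}
O. Chodosh and C. Li.
Immersions with small normal curvature.
arXiv:2602.15728, 2026.

\bibitem[CN13]{CN13}
J. Cheeger and A. Naber.
Quantitative stratification and the regularity of harmonic maps and minimal currents.
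\emph{Comm. Pure Appl. Math.} 66, 2013.

\bibitem[GL80]{GL80}
M. Gromov and H. B. Lawson.
Spin and scalar curvature in the presence of a fundamental group. I.
\emph{Ann. of Math.} 111, 1980.

\bibitem[Gro96]{Gro96}
M. Gromov.
Positive curvature, macroscopic dimension, spectral gaps and higher signatures.
In \emph{Functional Analysis on the Eve of the 21st Century, Vol. II}, Birkh\"auser, 1996.

\bibitem[Gro22]{Gro22}
M. Gromov.
Curvature, Kolmogorov diameter, Hilbert rational designs and overtwisted immersions.
arXiv:2210.13256, 2022.

\bibitem[Gro25]{Gro25}
M. Gromov.
Lectures on immersions with controlled curvatures.
arXiv:2511.01796, 2025.

\bibitem[Jan97]{Jan97}
S. Janson.
\emph{Gaussian Hilbert Spaces}.
Cambridge University Press, 1997.

\bibitem[Jia26]{Jia26}
R. Jia.
The sharp SYS cube inequality in all dimensions.
arXiv:2612.20934, 2026.

\bibitem[LUY24]{LUY24}
M. Lesourd, R. Unger, and S.-T. Yau.
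The positive mass theorem with arbitrary ends.
\emph{J. Differential Geom.} 128, 2024.

\bibitem[Pet24]{Pet24}
A. Petrunin.
Gromov's tori are optimal.
\emph{Geom. Funct. Anal.} 34, 2024. arXiv:2304.00886.

\bibitem[Raf26]{Raf26}
M. Raffaelli.
Normal curvature of immersed tori of dimension at most 18.
arXiv:2608.13726, 2026.

\bibitem[SY79]{SY79}
R. Schoen and S.-T. Yau.
On the structure of manifolds with positive scalar curvature.
\emph{Manuscripta Math.} 28, 1979.

\bibitem[SY17]{SY17}
R. Schoen and S.-T. Yau.
Positive scalar curvature and minimal hypersurface singularities.
arXiv:1704.05490, 2017.

\bibitem[Yak26]{Yak26}
G. Yakovlev.
The existence of non-equivariant Gromov tori.
arXiv:2608.14688, 2026.

\end{thebibliography}

\end{document}
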